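\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Ran}{\mathbb R_{\mathrm{an}}}
\newcommand{\Rexp}{\mathbb R_{\exp}}
\newcommand{\Ranexp}{\mathbb R_{\mathrm{an},\exp}}
\newcommand{\Pf}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
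\numberwithin{equation}{section}

\title{Mild parametrizations in the Pfaffian closure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\{X_t\subseteq(0,1)^n\mid t\in T\}$ be a family definable in the Pfaffian closure of $\Ran$. We prove that, for every $C>0$, the sets $X_t$ have definable $C$-mild parametrizations, uniformly in $t$. The proof rests on a Cauchy-type estimate for definable functions of one variable, in which one finite set of singular points serves for the derivatives of all orders. As a consequence, if $\dim X_t\le m<n$, the rational points of height at most $H$ on $X_t$ lie on $O((\log H)^\eps)$ hypersurfaces of degree at most $(\log H)^{m/(n-m)}$.
\end{abstract}

\maketitle

\section{Introduction}

To parametrize a bounded set of dimension $m$ is to write it as the union of the images of finitely many maps on $(0,1)^m$, called charts, whose derivatives are under control. A chart is $C$-mild if, for all $r$ at once, its derivatives of order $r$ are bounded by $A^rr!^{1+C}$. Pila introduced this condition in \cite{Pila06} to count rational points on Pfaffian curves. The existence of mild charts was a hypothesis in that work. As far as we know, it has remained unproved for general unrestricted Pfaffian curves.

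We prove that mild charts exist in every dimension, uniformly in families, throughout the Pfaffian closure $\Pf$ of $\Ran$. This o-minimal structure, constructed by Speissegger \cite{Spe}, expands $\Ranexp$ and defines all Pfaffian functions on intervals and on $\R^n$. It is closed under taking Rolle leaves of definable $1$-forms, and in particular under solving definable equations $y'=F(x,y)$ with $F$ of class $C^1$. It is strictly larger than $\Ranexp$ \cite{DMM97}.

There are two main results. Theorem \ref{thminterior} says that a definable family of functions $f_t:(0,1)\to[-1,1]$ satisfies
\[
|f_t^{(r)}(x)|\le\left(\frac{Ar^{1+\eps}}{\dist(x,\Sigma_t)}\right)^r\qquad\text{for all }r\ge1,
\]
where the sets $\Sigma_t$ are finite, definable and independent of $r$. Theorem \ref{thmmild} says that every definable family of subsets of $(0,1)^n$ has a uniform $C$-mild parametrization, for every $C>0$. The range of $C$ cannot be enlarged, since Yomdin \cite{Yom08} showed that uniformity fails for $C=0$ already for the hyperbolas $xy=t$.

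Parametrizations of a fixed order of smoothness go back to Yomdin and Gromov \cite{Yom87,Gro}. They exist in every o-minimal structure by Pila and Wilkie \cite{PW}, whereas definable mild parametrizations need not exist \cite{Thomas}. Jones, Miller and Thomas \cite{JMT} gave $0$-mild parametrizations of individual subanalytic sets, which covers restricted Pfaffian curves. Binyamini and Novikov \cite{BN} obtained uniform $2$-mild parametrizations of subanalytic families. Our starting point is the work of Van Hille \cite{VH}, which builds on that of Cluckers, Pila and Wilkie \cite{CPW}. It treats power-subanalytic families for $C>1$, and leaves open whether the range $C>0$, known for curves \cite{VHcurves}, can be reached in higher dimensions. All these positive results on mildness concern polynomially bounded structures. For $\Rexp$, mild parametrization was conjectured by Pila \cite{Pila10}; see also \cite[\S3.2]{Yom15}. Theorem \ref{thmmild} includes the existence statement in that conjecture.

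Later work has taken other routes. Binyamini, Novikov and Zak \cite{BNZ} proved Wilkie's conjecture by covering restricted sub-Pfaffian sets, up to a small error, by a number of $C^r$-charts polynomial in $r$; see \cite{Carmon} for exact covers in analytically generated structures. Recently Binyamini, Carmon and Novikov \cite{BCN} showed that the rational points of height at most $H$ on a set of dimension $m<n$ definable in $\Ranexp$ lie on $(\log H)^{O(1)}$ hypersurfaces of degree $O((\log H)^m)$. Theorem \ref{thmpoints} extends this statement to $\Pf$, with $O((\log H)^\eps)$ hypersurfaces of degree at most $(\log H)^{m/(n-m)}$.

The proofs in \cite{BN,CPW,VH,BCN} bring definable functions into the form of a monomial times a unit. We know of no such preparation theorem in $\Pf$, and we use the differential equations instead. The Pfaffian hypothesis implies that the linearized equation of a definable function is a product of first order operators with real coefficients. This allows a Newton iteration that improves holomorphic approximations of the function. The equations degenerate as the parameters vary, but in a nonstandard model they do so at only finitely many orders of magnitude. We pass each of these with a quadratic inequality that holds up to the singular points of a subanalytic set. A separate argument, valid in any o-minimal expansion of $\Rexp$, then leads from the one-variable estimate to parametrizations in all dimensions.

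Section \ref{secprelim} contains the definitions, the main statements and the results that we quote. Section \ref{secinterm} carries out the holomorphic approximation. In Section \ref{secmain} we prove the main theorems, comment on the proofs and give the diophantine application.

\section{Preliminaries}\label{secprelim}

We use multi-index notation for derivatives. Norms of vectors and distances are taken in the maximum norm. The word \emph{subanalytic} means definable in $\Ran$.

\subsection{Mild functions}

\begin{definition}
A function $f:(0,1)^m\to\R$ is \emph{$(A,B,C)$-mild} if it is $C^\infty$ and $|f^{(\nu)}|\le BA^{|\nu|}|\nu|!^{1+C}$ for all $\nu\in\N^m$. A map is $(A,B,C)$-mild if its components are.

Let $A\ge1$ and let $r\ge1$ be an integer. A function is \emph{$(A,r)$-approximable} on a segment if it differs there by at most $Ae^{-r/A}$ from a polynomial of degree at most $Ar$.
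\end{definition}

Approximability becomes weaker as $A$ grows. The next lemma is a form of the classical description of Gevrey classes by rates of approximation.

\begin{lemma}\label{lemapprox}
Given $m$, $A\ge1$ and $C>0$, there is an $A'$ such that the following holds for every $f:(0,1)^m\to[-1,1]$.
\begin{enumerate}
\item If $f$ is $(A,1,C)$-mild, then for all $r$ it is $(A',r)$-approximable on all segments of length at most $r^{-C}/A'$ parallel to a coordinate axis.
\item If for all $r$ the function $f$ is $(A,r)$-approximable on all segments of length at most $r^{-C}/A$ parallel to a coordinate axis, then it is $(A',1,C)$-mild.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Taylor's formula. In (2), the constants $A_i$ depend only on $m,A,C$. Put $\ell_r=r^{-C}/A$. Interpolation at Chebyshev nodes is a projection of norm $O(Ar)$ onto the polynomials of degree at most $Ar$. Apply it in each variable in turn. On each open cube of side $\ell_r$ in $(0,1)^m$, this gives a polynomial of degree at most $Ar$ in each variable that is within $A_1e^{-r/A_1}$ of $f$.

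Given $x$, choose nested such cubes $Q_r\ni x$ for $r=1,2,4,\dots$, centred at $x$ whenever possible, and let $p_r$ be the polynomials. By Bernstein's inequality, a polynomial of degree $n$ bounded by $1$ on an interval of length $\ell$ is bounded by $e^{O(n\sqrt\eta)}$ on its complex $\eta\ell$-neighbourhood, for $\eta\le1$. Hence $|p_{2r}-p_r|\le A_2e^{-r/A_2}$ on the complex $\ell_r/A_2$-neighbourhood of $Q_{2r}$. Cauchy's inequalities give, on $Q_R$,
\[
|p_R^{(\nu)}|\le A_3\,\nu!\sum_{r=1,2,4,\dots}(A_3r^C)^{|\nu|}e^{-r/A_3}\le A_4^{|\nu|+1}|\nu|!^{1+C}=:M_\nu .
\]
Let $\nu\ne0$, let $\Delta_h^\nu$ be the finite difference with step $h>0$, and let $R$ be the largest power of $2$ with $\ell_R>2|\nu|h$. Since $e^{-R/A_1}=o(h^{|\nu|})$, comparison with $p_R$ gives $h^{-|\nu|}|\Delta_h^\nu f(x)|\le M_\nu+o(1)$ as $h\to0$, locally uniformly in $x$. Thus $f$ is continuous and its distributional derivatives are bounded by the numbers $M_\nu$. It is therefore $C^\infty$, and $(A_4^2,1,C)$-mild because $|f|\le1$.
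\end{proof}

\subsection{Main results}
A \emph{family of singular sets} is a definable family of finite sets $\Sigma_t$ with $\{0,1\}\subseteq\Sigma_t\subseteq[0,1]$. By o-minimality their cardinalities are bounded.

\begin{definition}
An o-minimal expansion of the real field has \emph{interior estimates} if the following holds. For every definable family $f_t:(0,1)\to[-1,1]$ and every $\eps>0$, there are a constant $A$ and a family of singular sets $\Sigma_t$ such that $f_t$ is $C^\infty$ outside $\Sigma_t$ and
\begin{equation}\label{eqinterior}
|f_t^{(r)}(x)|\le\left(\frac{Ar^{1+\eps}}{\dist(x,\Sigma_t)}\right)^r
\end{equation}
for all $t$, all $x\notin\Sigma_t$ and all $r\ge1$.
\end{definition}

\begin{theorem}\label{thminterior}
The Pfaffian closure $\Pf$ of $\Ran$ has interior estimates.
\end{theorem}

\begin{theorem}[Mild parametrization]\label{thmmild}
Let $\cS=\Pf$, or more generally let $\cS$ be an o-minimal expansion of $\Rexp$ with interior estimates. Let $\{X_t\mid t\in T\}$ be an $\cS$-definable family of nonempty subsets of $(0,1)^n$ of dimension at most $m$, and let $C>0$. Then there are constants $c$ and $A$ and $\cS$-definable maps $f_1,\dots,f_c:T\times(0,1)^m\to(0,1)^n$ such that, for every $t\in T$, the maps $f_{l,t}=f_l(t,\cdot)$ are $(A,1,C)$-mild and
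\[
X_t=\bigcup_{l=1}^c\im(f_{l,t}).
\]
\end{theorem}

As in \cite{BN,VH}, put $|f|_r=\sup_{x,\,|\nu|\le r}|f^{(\nu)}(x)|/|\nu|!$. Covering $(0,1)^m$ by cubes of side $1/(Ar^C)$ and rescaling gives the following.

\begin{corollary}
For a family as in Theorem \ref{thmmild} and $\eps>0$, there is a constant $c$ such that, for all $r\ge1$ and $t\in T$, the set $X_t$ is the union of the images of at most $cr^\eps$ definable maps $f:(0,1)^m\to X_t$ with $|f|_r\le1$.
\end{corollary}

\subsection{Results and terminology of o-minimality}
We use cell decomposition, definable choice and uniform finiteness without comment.

Let $M\subseteq\R^N$ be a subanalytic $C^2$ manifold. Let $TM=E_0\supseteq E_1\supseteq\dots\supseteq E_k$ be subanalytic $C^1$ distributions, with $E_i$ of codimension $i$. A \emph{nested integral manifold} is a sequence of immersed manifolds $V_0\supseteq\dots\supseteq V_k$ in $M$ such that $T_uV_i=E_i(u)$ for all $u\in V_i$. Besides o-minimality and the definability of $\exp$, we need only the following property of $\Pf$. It combines the Main Theorem, Corollary 1 and the fibre cutting lemma of \cite{LS}; there the $V_k$ are moreover nested Rolle leaves.

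\begin{theorem}[Lion--Speissegger]\label{thmLS}
Every set definable in $\Pf$ is a finite union of sets $\Pi(V_k)$, where $V_0\supseteq\dots\supseteq V_k$ is a nested integral manifold, $V_k$ is definable in $\Pf$, and $\Pi$ is a coordinate projection whose restriction to $V_k$ is an immersion.
\end{theorem}

We also use four facts about $\Ran$.
\begin{enumerate}
\item[(S1)] Subanalytic functions are given piecewise by terms built from real constants, field operations, roots and restricted analytic functions \cite[\S2]{DMM94}.
\item[(S2)] For every subanalytic $\psi:\R^p\to\R$ there are a constant $A$ and a nonempty, closed, nowhere dense subanalytic set $Z$ such that, outside $Z$, the function $\psi$ is $C^1$ and $|\nabla\psi|\le A|\psi|/\dist(\cdot,Z)$. Indeed, the preparation theorem \cite{LR} in the variable $x_j$ gives $|x_j-\zeta|\,|\partial_j\psi|\le A|\psi|$ on each of finitely many cells, where the centre $\zeta$ depends on the other variables. One lets $Z$ contain the boundaries of the cells and the graphs of the centres.
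\item[(S3)] A bounded subanalytic set is a finite union of subanalytic manifolds in each of which any two points $x,y$ are joined by a piecewise $C^1$ path of length at most $A|x-y|$, for a constant $A$ \cite{Kurdyka}.
\item[(S4)] Let $K$ be an elementary extension of $\Ran$ that is the definable closure of finitely many elements. The value group of the natural valuation of $K$ has finite dimension over $\Q$ \cite[\S3]{DMM94}. Every convex subring $\mathcal O\supseteq\R$ of $K$, with maximal ideal $\mathfrak m$, contains an elementary substructure $K_0$ of $K$ such that $\mathcal O=K_0+\mathfrak m$ \cite[\S\S2, 4]{DL}.
\end{enumerate}

\section{Intermediate results}\label{secinterm}

In this section we work in a $(2^{\aleph_0})^+$-saturated nonstandard extension. Definable means definable in $\Pf$. Definable and subanalytic objects are standard, and we use the same symbols for their extensions. A quantity is \emph{finite} if it is bounded by a standard number. The symbols $O(a)$ and $o(a)$ denote a finite and an infinitesimal multiple of $a$, and $b\ll a$ means $b=o(a)$. Holomorphic functions are internal and take real values on the real axis.

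Fix a definable function $f:T\times(0,1)\to[-1,1]$. Fix possibly nonstandard $t\in T$, $x_0\in(0,1)$ and $\delta>0$ such that
\begin{equation}\label{eqgeneric}
|\sigma(t,\delta)-x_0|>2\delta\quad\text{for every definable function }\sigma .
\end{equation}
Fix also a standard $\eps\in(0,1)$ and an infinite integer $r$, and put $\rho=r^{-\eps}$. Our aim is the following statement.

\begin{proposition}\label{propkey}
For some standard $A$, the function $f_t$ is $(A,r)$-approximable on the segment $|x-x_0|\le\delta\rho/A$.
\end{proposition}

\subsection{A field of functions}
Let $\cH$ be the set of functions $x\mapsto g(t,\delta,x_0+\delta x)$ on $[-2,2]$, with $g$ definable. By \eqref{eqgeneric} and o-minimality, a tuple from $\cH$ that lies in a definable set for one value of $x$ lies in it for all $x$. We then say that the tuple lies in that set. In particular, the elements of $\cH$ have constant sign and are differentiable to every standard order. So $\cH$ is an ordered field with the derivation $D=\dd/\dd x$, and an element that is finite at one point has a standard bound on $[-2,2]$.

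\begin{lemma}\label{lemreal}
Let $g\in\cH$.
\begin{enumerate}
\item If $g$ is finite, so are its derivatives of standard order.
\item Let $g\neq0$ and $\ell=3+\bigl|\log|g|\bigr|$. Then $g'/g=O(\ell\log^2\ell)$. On $[-\rho,\rho]$ we have $\ell=(1+O(\rho\log^2r))\,\ell(0)$ if $\ell(0)\le r^2$, and $\ell\ge r^2/2$ otherwise.
\item If $M\ge|g(0)|$ and $\log M=O(\log r)$, then $|g-g(0)|\le Mr^{-\eps/2}$ on $[-\rho,\rho]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $g'$ is monotone, $|g'(0)|\le2\sup|g|$. This proves (1). By (1), the derivative of $1/\log\ell\in\cH$ is finite. This is the first assertion of (2), and integration gives the second. In (3), suppose first that $\log|g(0)|=O(\log r)$. Then (2) gives $g/g(0)=1+O(\rho\log^3r)$. Otherwise $|g|\le r^{-N}$ on $[-\rho,\rho]$ for every standard $N$.
\end{proof}

The pair $(t,x_0+\delta x)$ lies in a cell on which $f$ is $C^1$. Apply Theorem \ref{thmLS} to the graph of $f$ over this cell. By definable choice, we obtain a nested integral manifold $V_0\supseteq\dots\supseteq V_k$ and a tuple $u$ from $\cH$ that lies in $V_k$ and satisfies
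\[
\Pi u(x)=(t,\ x_0+\delta x,\ f_t(x_0+\delta x)).
\]
Put
\[
K=\{\varphi(\delta,u)\mid\varphi\text{ subanalytic}\}\subseteq\cH .
\]
This is a finitely generated elementary extension of $\Ran$, and it contains $\bar x=x_0+\delta x$ and $\bar f=f_t(\bar x)$.

On a subanalytic open subset of $M$ containing $u$, choose subanalytic $C^1$ forms $\omega_1,\dots,\omega_k$ with $E_i=\ker\omega_1\cap\dots\cap\ker\omega_i$. The coordinates $(t,\bar x)$ define an immersion of $V_k$. Hence their differentials and the $\omega_i$ span the cotangent space of $M$ at $u$. The values of these forms on the velocity $u'$ are $0$ or $\delta$, so $u'$ has coordinates in $K$. It follows that $K$ is closed under $D$.

The \emph{rank} of a tuple from $K$ is the least dimension of a subanalytic set in which it lies. A tuple $v\in K^p$ is \emph{independent} if it has rank $p$. In that case, every subanalytic condition satisfied by $v$ holds on an open subanalytic cell containing $v$.

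\subsection{The linearized equation}
Choose an independent tuple $v\in K^p$ that generates $K$. Each $g\in K$ equals $\varphi(v)$ for a subanalytic $\varphi$, which is analytic and unique near $v$. Let $\Omega\cong K^p$ be the space of subanalytic $1$-forms near $v$, and put $\dd g=\dd\varphi\in\Omega$. Write $v'=\xi(v)$ with $\xi$ subanalytic, and let $D$ act on $\Omega$ as the Lie derivative along $\xi$. Then $D(\dd g)=\dd g'$ and $D(g\omega)=g'\omega+gD\omega$.

A \emph{split operator} is a product $L=L_1\cdots L_q$ in which each $L_i$ is $D-c_i$ or $c_iD-1$, with $c_i\in K$ finite. We write $L=\sum_{j=0}^qa_jD^j$. The $a_j$ are polynomials in the $c_i$ and their derivatives, so they are finite.

\begin{lemma}\label{lemsplit}
For every $g\in K$ there is a split operator with $\sum_ja_j\,\dd g^{(j)}=0$.
\end{lemma}

\begin{proof}
Write $u=\mathbf u(v)$, where $\mathbf u$ is a subanalytic map into $M$, and put $e_i=\mathbf u^*\omega_i$. The function $e_i(\xi)$ vanishes at $v$, hence near $v$. By Cartan's formula, $De_i$ is therefore the pullback of the covector $\dd\omega_i(u',\cdot)$. The form $\omega_i$ vanishes on $V_i$, so $\dd\omega_i$ does too, and $u'$ is tangent to $V_i$. Thus this covector vanishes on $E_i(u)$, and $De_i$ is a linear combination of $e_1,\dots,e_i$.

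Continue the sequence $e_1,\dots,e_k$ by $\dd\delta$ and the differentials of the coordinates of $t$, which are killed by $D$, and finally by $\dd\bar x$, for which $D(\dd\bar x)=\dd\delta$. The resulting sequence spans $\Omega$. The span $\Omega_i$ of its first $i$ members is stable under $D$, and $\dim\Omega_i/\Omega_{i-1}\le1$. So for $\omega\in\Omega_i$ there is a $\lambda\in K$ with $(D-\lambda)\omega\in\Omega_{i-1}$. If $\lambda$ is infinite, we use $\lambda^{-1}D-1$ instead. Starting from $\omega=\dd g$ and repeating, we obtain a split operator that kills $\dd g$.
\end{proof}

Such a relation gives a quadratic inequality with a standard constant, however close we are to the singularities of the equations.

\begin{lemma}\label{lemquadratic}
Let $w\in K^n$ be finite. Suppose we are given finitely many relations $\sum_jb_j\,\dd y_j=0$, where the $b_j$ and $y_j$ are coordinates of $w$. Then $w$ lies in a compact subanalytic set $X$ such that, for a standard $A$ and each of the relations,
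\[
\Bigl|\sum_jb_j(x)\,(y_j(x)-\tilde y_j)\Bigr|\le A\,|w(x)-\tilde w|^2\qquad(x\in[-2,2],\ \tilde w\in X).
\]
Here the $\tilde y_j$ are the corresponding coordinates of $\tilde w$.
\end{lemma}

\begin{proof}
Let $Y$ be a bounded subanalytic manifold of least dimension containing $w$, and write $w=\mathbf w(v)$. On an open cell $B$ containing $v$, the map $\mathbf w$ has values in $Y$, has constant rank, and pulls back the forms $\sum b_j\,\dd y_j$ on $\R^n$ to zero. By the choice of $Y$ it is a submersion, so these forms vanish on the open subset $\mathbf w(B)$ of $Y$. Apply (S3) to $\mathbf w(B)$, and let $X$ be the closure of the piece containing $w$. Along a path of length $O(|w(x)-\tilde w|)$ from $\tilde w$ to $w(x)$ in this piece,
\[
\sum_jb_j(x)(y_j(x)-\tilde y_j)=\int\sum_j(b_j(x)-b_j)\,\dd y_j=O(|w(x)-\tilde w|^2).
\]
The inequality extends to $X$ by continuity.
\end{proof}

\subsection{Holomorphic approximations}
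A \emph{lens} is a domain
\[
U(\alpha,\beta)=\{\alpha\tanh\zeta\mid|\im\zeta|<\beta\},\qquad0<\alpha\le\rho,\quad0<\beta\le\pi/8,
\]
for which neither $\alpha/\rho$ nor $\beta$ is infinitesimal. It is convex, and is bounded by two circular arcs that meet the real line at $\pm\alpha$ at the angle $2\beta$. It contains the disc $|z|<\alpha\tan\beta$, and hence the disc $|z|<1/r$. Its \emph{axis} is $(-\alpha,\alpha)$. Suppose that $F$ is holomorphic with $|F|\le M$ on $U(\alpha,\beta)$ and $|F|\le\eta\le M$ on the axis. The three lines theorem gives
\begin{equation}\label{eqthree}
|F|\le\eta^\gamma M^{1-\gamma}\quad\text{on }U(\alpha,(1-\gamma)\beta),\qquad0<\gamma<1 .
\end{equation}
We also use the Landau--Kolmogorov inequality: on the axis of a lens, for standard $j\le n$,
\begin{equation}\label{eqLK}
|h|\le\eta\le1,\quad|h^{(n)}|\le r^{O(1)}\quad\Longrightarrow\quad|h^{(j)}|\le r^{O(1)}\eta^{1-j/n}.
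\end{equation}

Say that a holomorphic function $\tilde c$ \emph{matches} $c\in K$ on a lens if, on that lens,
\[
|\tilde c-c(0)|\le\tfrac1{10}\max(|c(0)|,r^{-20}).
\]
The next lemma is the linear step of the Newton iteration.

\begin{lemma}\label{lemlinear}
Let $g\in K$ be finite and let $L$ be a split operator. There is a standard $N$ with the following property. Let $U$ be a lens and let $\kappa,\eta\in(0,1]$, not necessarily standard. Let $G_0,\dots,G_q$ and $\tilde c_1,\dots,\tilde c_q$ be holomorphic on $U$, with $|G_j|\le r$ and $\tilde c_i$ matching $c_i$. Suppose that, on the axis,
\[
|c_i-\tilde c_i|\le\kappa^2,\qquad|g^{(j)}-G_j|\le\eta,\qquad\Bigl|\sum_ja_j(g^{(j)}-G_j)\Bigr|\le\kappa\eta .
\]
Then there is a holomorphic $F$ on $(1-N/r)U$ with $|F|\le r^N$, such that $|g-F|\le r^N(\kappa\eta+e^{-r^2})$ on the axis.
\end{lemma}

\begin{proof}
All exponents $O(1)$ below depend only on $q$. Put $U_n=(1-n/r)U$. By convexity, $U_n$ contains the $r^{-2}$-neighbourhood of $U_{n+1}$.

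Let $\tilde L=\tilde L_1\cdots\tilde L_q=\sum\tilde a_jD^j$ be obtained from $L$ by replacing $c_i$ by $\tilde c_i$. Cauchy's inequalities and \eqref{eqLK} give $|\tilde a_j|\le r^{O(1)}$ on $U_1$, and $|\tilde a_j-a_j|\le r^{O(1)}\kappa$ on its axis. On that axis we thus have
\[
\Bigl|\tilde Lg-\sum_j\tilde a_jG_j\Bigr|=\Bigl|\sum_j\tilde a_j(g^{(j)}-G_j)\Bigr|\le r^{O(1)}\kappa\eta ,
\]
and the functions $\tilde L_{i+1}\cdots\tilde L_qg$ are bounded by $r^{O(1)}$. We remove the factors one at a time by means of the following claim.

\emph{Let $y$ be $C^1$ on the axis of $U_n$ and let $G$ be holomorphic on $U_n$, both bounded by $r^{O(1)}$. If $|\tilde L_iy-G|\le\eta'$ on the axis, there is a holomorphic $Y$ on $U_{n+2}$, bounded by $r^{O(1)}$, with $|y-Y|\le r^{O(1)}(\eta'+e^{-r^2})$ on the axis.}

Suppose first that $L_i=D-c_i$ or that $|c_i(0)|\ge r^{-20}$. Dividing by $\tilde c_i$ if necessary, at the cost of a factor $2r^{20}$, we may assume that $\tilde L_i=D-\Lambda$. Here either $\Lambda$ is finite, or one of $\pm\Lambda$ has argument in $[-\pi/4,\pi/4]$ throughout $U$. In the second case we may assume, by the symmetry $x\mapsto-x$, that it is $-\Lambda$. Let $-\alpha$ be the left corner of $U_{n+1}$, and put
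\[
Y(z)=y(-\alpha)\,e^{\int_{-\alpha}^z\Lambda}+\int_{-\alpha}^ze^{\int_\zeta^z\Lambda}\,G(\zeta)\,\dd\zeta .
\]
For $z\in U_{n+1}$, the segment from $-\alpha$ to $z$ makes an angle at most $\pi/4$ with the real line. Along it all the exponents have real part at most $1$. This bounds $Y$. The same formula applied to $y-Y$ gives $|y-Y|=O(\eta')$ on the axis.

In the remaining case $\tilde L_i=\tilde cD-1$ with $|\tilde c|\le2r^{-20}$. Cauchy's inequality on discs of radius $r^{-4}$ gives $|(\tilde cD)^jG|\le(2r^{-16})^j\sup|G|$ on $U_{n+1}$, for $j\le r^2$. Put
\[
Y=-\sum_{0\le j<r^2}(\tilde cD)^jG .
\]
Then $\tilde L_iY=G-(\tilde cD)^{r^2}G$, so $h=y-Y$ satisfies $|\tilde ch'-h|\le\eta'+e^{-r^2}$ on the axis of $U_{n+1}$. A solution of $\dot x=\tilde c(x)$ that starts on the axis of $U_{n+2}$ stays in $U_{n+1}$ up to time $r^2$. Integrating the derivative of $e^{-\tau}h(x(\tau))$ over this time gives
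\[
|h(x(0))|\le e^{-r^2}\sup|h|+\eta'+e^{-r^2}.\qedhere
\]
\end{proof}

To measure accuracy we use a seminorm of the kind introduced by Robinson \cite{Rob}. A \emph{scale} is a number $s$ with $\log r\le s\le r$. For an internal function $h$ on the axis of a lens, put
\[
\|h\|=\|h\|_s=\inf\{\mu>0\text{ standard}\mid|h|\le\mu^s\text{ on the axis of some lens}\}\in[0,\infty].
\]
This is ultrametric, and submultiplicative on functions of finite seminorm. For $g\in K$, Lemma \ref{lemreal}(2) shows that $\log\|g\|$ is the standard part of $s^{-1}\log|g(0)|$, and that $\|gh\|=\|g\|\|h\|$ if $0<\|g\|<\infty$. Note that $\|r\|=1$ if $s\gg\log r$.

Let $\cA=\cA_s$ be the ring of functions that are holomorphic and bounded by $e^{O(s)}$ on some lens. Let $\cB\subseteq\cA$ be the ring of those bounded by $r^{O(1)}$ on some lens. Put
\[
\theta(h)=\theta_s(h)=\inf_{F\in\cA}\|h-F\| ,
\]
taking the maximum over the coordinates if $h$ is a tuple. We consider two properties of a scale.
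\begin{enumerate}
\item[$Q(s)$:] for every finite $g\in K$ there is an $F\in\cB$ with $\|g-F\|_s<1$.
\item[$P(s)$:] $Q(s)$ holds, and $\theta_s(g)=0$ for every finite $g\in K$.
\end{enumerate}
We will pass from $P(\log r)$, which is easy, to $Q(r)$.

\begin{lemma}\label{lembasic}
Let $s$ be a scale. In (3) and (4), assume $Q(s)$.
\begin{enumerate}
\item If $F\in\cA$ and $\|F\|<\mu$, with $\mu$ standard, then $|F|\le\mu^s$ on some lens.
\item Let $g\in K$, $F\in\cB$, $M\ge|g(0)|$ and $\log M=O(\log r)$. If $|F-g|\le Mr^{-c}$ on the axis of a lens, with $c>0$ standard, then $F-g(0)=o(M)$ on some lens.
\item If $g\in K$ is finite, $F\in\cA$ and $\|g-F\|<1$, then $F\in\cB$, and $F-g(0)=o(1)$ on some lens.
\item If $g\in K$ and $0<\|g\|<\infty$, there is a holomorphic $b$ with $b=o(s)$ on some lens and $\|\log(g/g(0))-b\|<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply \eqref{eqthree} with a standard $\gamma$ close to $1$. For (2), do the same with $(F-g(0))/M$, using Lemma \ref{lemreal}(3). For (3), take $F_1\in\cB$ with $\|g-F_1\|<1$. By (1), $F-F_1$ is bounded on some lens, so $F\in\cB$. Then (2) applies with $M=1+|g(0)|$.

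In (4) we can take $b=0$ if $s=O(\log r)$, by Lemma \ref{lemreal}(3). Let $s\gg\log r$ and $\lambda=g'/g$. By Lemma \ref{lemreal}(2), $\lambda(0)=O(s\log^2r)$. There is a holomorphic $\Lambda$ with $\|\lambda-\Lambda\|<1$ and $\Lambda=O(1+|\lambda(0)|)$ on some lens. If $\lambda$ is finite, this follows from (3). Otherwise we approximate $1/\lambda$ by $Q(s)$, apply (2) with $M=1/|\lambda(0)|$, and take the reciprocal. Since $\rho\log^2r$ is infinitesimal, $b(z)=\int_0^z\Lambda$ is as required.
\end{proof}

We next substitute holomorphic approximations into subanalytic functions.

\begin{lemma}\label{lemeval}
Assume $Q(s)$. Let $v\in K^p$ be finite and independent, $p\ge1$, and let $\varphi:\R^p\to\R^n$ be subanalytic. There is a nonempty, closed, nowhere dense subanalytic set $Z\subseteq\R^p$ such that, if $\|\dist(v,Z)\|>0$, the following holds for some standard $N$. For every $\tilde v\in\cA^p$ with $\|\tilde v-v\|<\|\dist(v,Z)\|$, there is a lens $U$ such that the map $(x,h)\mapsto\varphi(\tilde v(x)+h)$ of real arguments extends holomorphically to
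\[
U\times\{h\mid|h|<e^{-Ns}\},
\]
and the extension is bounded by $e^{Ns}$. The number $N$ does not depend on $\tilde v$.
\end{lemma}

\begin{proof}
By (S1), there is a finite list of subanalytic functions $\psi_i$ with $\psi_i(v)\neq0$, containing the components of $\varphi$ that do not vanish at $v$, in which each member is, near $v$, one of the following:
\begin{itemize}
\item a coordinate, a standard constant, or a sum or product of earlier members;
\item a rational power of a positive earlier member;
\item a standard convergent power series in earlier members that are infinitesimal at $v$.
\end{itemize}
Choose $Z$ so that the component of its complement containing $v$ is bounded, and so that on this component these descriptions and (S2) hold, the $\psi_i$ do not vanish, and the remaining components of $\varphi$ are zero. By the \L ojasiewicz inequality, $\|\dist(v,Z)\|>0$ implies $0<\|\psi_i(v)\|<\infty$. Integrating (S2) along the segment from $v(x)$ to $\tilde v(x)$ gives
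\begin{equation}\label{eqrelative}
\|\psi_i(\tilde v)/\psi_i(v)-1\|<1 .
\end{equation}

We construct the extensions $\Psi_i(z,h)$ by induction, starting with $e^{-N}<\|\dist(v,Z)\|$. At each step we shrink $U$ and increase $N$. Coordinates are handled by Lemma \ref{lembasic}(3), and constants, sums and products are clear.

Suppose that $\psi_j(v)$ is infinitesimal. By \eqref{eqrelative} and Lemma \ref{lembasic}(3), $\Psi_j(z,0)$ is infinitesimal on some lens. By Cauchy's inequality in $h$, so is $\Psi_j(z,h)$ for $|h|<e^{-3Ns}$. This deals with power series.

Suppose that $\psi_j(v)>0$, and take $b$ from Lemma \ref{lembasic}(4) for $g=\psi_j(v)$. The function $\Psi_j(z,0)e^{-b(z)}/g(0)-1$ lies in $\cA$ and has seminorm less than $1$, by \eqref{eqrelative}. So it is infinitesimal on some lens. Cauchy's inequality in $h$ then gives
\[
\Psi_j(z,h)=g(0)e^{b(z)}(1+o(1))\qquad\text{for }|h|<e^{-N's},
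\]
with $N'$ depending only on $N$ and $\|g\|$. Hence every rational power $\Psi_j^\lambda$ is holomorphic there, and bounded by $g(0)^\lambda e^s$. None of the increases of $N$ depended on $\tilde v$.
\end{proof}

\begin{lemma}\label{lemdense}
Assume $Q(s)$. Let $w\in K^n$ lie in a compact subanalytic set $X$, and let $\theta(w)<\mu<1$. Then there is a $\tilde w\in\cA^n$ with $\|w-\tilde w\|\le\mu$ that maps the axis of some lens into $X$.
\end{lemma}

\begin{proof}
Among the tuples $w_1\in K^n$ that lie in $X$ and satisfy $\|w-w_1\|\le\mu$, choose one of least rank $p$. If $p=0$, it is constant and we take $\tilde w=w_1$.

Otherwise $w_1$ lies in a subanalytic manifold of dimension $p$ inside $X$. Choose a coordinate projection $\pi$ to $\R^p$ over which the tangent space at $w_1$ is a graph with finite slope. Then $v=\pi w_1$ is independent, and $w_1=W(v)$ for a subanalytic $C^1$ section $W:B\to X$ of $\pi$ with bounded derivative, defined on an open cell $B$. Extend $W$ by zero, take $Z$ from Lemma \ref{lemeval}, and add the boundary of $B$ to $Z$.

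We claim that $\|\dist(v,Z)\|>\mu$. Suppose not, and let $z\in K^p$ be a point of $Z$ nearest to $v$. Along the segment from $v$ to $z$, the map $W$ tends to a tuple $w_2\in K^n$ in $X$ with $\|w_2-w_1\|\le\mu$. This tuple lies in the frontier of $W(B\setminus Z)$, which has dimension less than $p$. Since $\|w-w_2\|\le\mu$, this contradicts the choice of $w_1$.

Now take $\tilde v\in\cA^p$ with $\|\tilde v-\pi w\|\le\mu$. Then $\|\tilde v-v\|\le\mu$, so $\tilde w=W(\tilde v)$ lies in $\cA^n$ by Lemma \ref{lemeval}. As $W$ has bounded derivative, $\|\tilde w-w_1\|\le\mu$.
\end{proof}

\subsection{Raising the accuracy}
We first treat a scale that is the logarithmic size of an element of $K$. These are the scales at which the equations can degenerate.

\begin{proposition}\label{proplevel}
Suppose that $s\gg\log r$ and that some $g_0\in K$ satisfies $0<\|g_0\|_s<1$. Then $Q(s)$ implies $P(s)$.
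\end{proposition}

\begin{proof}
Let $g\in K$ be finite, and suppose that $\mu_0=\theta(g)>0$. By $Q(s)$ we have $\mu_0<1$. If $F\in\cA$ and $\|g-F\|<1$, then $F\in\cB$. So \eqref{eqLK}, with $n$ arbitrarily large, gives $\|g^{(j)}-F^{(j)}\|\le\|g-F\|$. Hence $\theta(g^{(j)})\le\mu_0$ for all standard $j$.

Take a split operator for $g$ from Lemma \ref{lemsplit}. Assume that $g_0>0$, and take $b$ for $g_0$ from Lemma \ref{lembasic}(4). Choose a standard $\kappa<1$ such that $\kappa^2$ exceeds all the numbers
\[
\mu_0,\qquad\theta(a_j),\qquad\theta(c_i),\qquad\|\log(g_0/g_0(0))-b\| .
\]
Every rational power $\tau=g_0^\lambda$ is approximated by $g_0(0)^\lambda e^{\lambda b}\in\cA$ with relative error of seminorm at most $\kappa^2$. Therefore $\theta(\tau a_j)\le\kappa^2\|\tau\|$, whatever $\lambda$ is. Choose $\lambda$, and then a standard $\mu$, such that
\[
\mu_0<\mu<\kappa\|\tau\|<\mu_0/\kappa .
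\]
Then $\|\tau\|<1$, and the finite tuple
\[
w=(g,g',\dots,g^{(q)},\tau a_0,\dots,\tau a_q)
\]
satisfies $\theta(w)\le\mu_0$.

Apply Lemma \ref{lemquadratic} to the relation $\sum\tau a_j\,\dd g^{(j)}=0$, and then Lemma \ref{lemdense} to the resulting set $X$. We obtain $G_0,\dots,G_q\in\cA$ with
\[
\|g^{(j)}-G_j\|<\mu,\qquad\Bigl\|\sum_ja_j(g^{(j)}-G_j)\Bigr\|<\frac{\mu^2}{\|\tau\|}<\kappa\mu .
\]
Choose $\tilde c_i\in\cA$ with $\|c_i-\tilde c_i\|<\kappa^2$. By Lemma \ref{lembasic}(2) and (3), on some lens the $G_j$ are finite and $\tilde c_i$ matches $c_i$. Lemma \ref{lemlinear}, with $\kappa^s$ and $\mu^s$ in place of $\kappa$ and $\eta$, gives $\theta(g)\le\kappa\mu<\mu_0$. This is a contradiction.
\end{proof}

Between two such scales, the Newton iteration can be run with fixed equations.

\begin{proposition}\label{propgap}
Let $s\ll s'$ be scales such that $\|g\|_s=0$ implies $\|g\|_{s'}<1$ for $g\in K$. Then $P(s)$ implies $Q(s')$.
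\end{proposition}

\begin{proof}
Seminorms refer to $s$. Apply (S4) to $\mathcal O=\{g\in K\mid\|g\|<\infty\}$, whose maximal ideal is $\mathfrak m=\{g\mid\|g\|=0\}$. The nonzero elements of $K_0$ have positive seminorm. As $K$ is finitely generated, $K_0$ is generated by an independent tuple $v\in K^p$, which we may take finite. Let $g\in K$ be finite. If $p=0$, then $g\in\R+\mathfrak m$ and a constant approximates $g$. Assume that $p\ge1$.

\emph{The fixed equations.} For each $v_l$ take a split operator from Lemma \ref{lemsplit}, with coefficients $c_{l,i}$ and $a_{l,j}$. Let $w$ list $g$, all $c_{l,i}$, all $a_{l,j}$ and the corresponding derivatives $v_l^{(j)}$. Let $X$ be given by Lemma \ref{lemquadratic} for the relations $\sum_ja_{l,j}\,\dd v_l^{(j)}=0$.

Since $\mathcal O=K_0+\mathfrak m$, there is a subanalytic map $W$ with $\|w-W(v)\|=0$. The element $\dist(W(v),X)$ lies in $K_0\cap\mathfrak m$, so it is zero. After changing $W$ away from $v$, we may assume that it maps $\R^p$ into $X$. By hypothesis there is a standard $c\in(0,1)$ such that, on the axis of some lens,
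\[
|w-W(v)|\le\eta_*:=e^{-cs'} .
\]

Apply Lemma \ref{lemeval} to $W$. Here $\|\dist(v,Z)\|>0$, because this distance is a nonzero element of $K_0$. Take $N\ge20$ large enough for that lemma, and for Lemma \ref{lemlinear} applied to each $v_l$. Put $E=e^{3Ns}$ and $\eta_0=E^{-N_1}$, where $N_1$ is a sufficiently large standard number. By $P(s)$, there is a holomorphic $\tilde v_0$ on a lens $U_0=U(\alpha_0,\beta_0)$, finite there, with $|\tilde v_0-v|\le\eta_0$ on the axis.

Let $\mathbf W(z,h)$ be the extension of $W(\tilde v_0(x)+h)$. By Cauchy's inequality it is $E$-Lipschitz in $h$ for $|h|\le E^{-1}$. Hence $|\mathbf W(\cdot,0)-w|\le E\eta_0+\eta_*$ on the axis. By Lemma \ref{lembasic}(2) and (3), and since $E^{-1}=o(r^{-20})$, we can shrink $U_0$ so that the following holds:
\begin{equation}\label{eqmatch}
\text{for }|h|\le E^{-2},\text{ each coordinate of }\mathbf W(\cdot,h)\text{ matches that of }w\text{ on }U_0 .
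\end{equation}

\emph{The iteration.} Put
\[
\eta_n=\eta_0^{(5/4)^n},\quad\gamma_n=(n+2)^{-2},\quad\alpha_{n+1}=(1-N/r)\alpha_n,\quad\beta_{n+1}=(1-\gamma_n)\beta_n ,
\]
and $U_n=U(\alpha_n,\beta_n)$. Let $n_*$ be the least, possibly infinite, integer with $\eta_{n_*}\le\eta_*$. Since $\eta_*\ge e^{-r}$, we have $n_*=O(\log r)$. So $\alpha_n\ge\alpha_0/2$ and $\beta_n\ge\beta_0/2$ for $n\le n_*$, and these $U_n$ are lenses. Also $(5/4)^i\gamma_i\ge c_0(i+1)$ for an absolute constant $c_0>0$, so that $\sum_iE\eta_i^{\gamma_i}\le E^{-2}$ when $N_1$ is large.

We show by internal induction on $n\le n_*$ that there is a holomorphic $\tilde v_n$ on $U_n$ with
\[
|\tilde v_n-v|\le\eta_n\ \text{ on the axis},\qquad|\tilde v_n-\tilde v_0|\le\sum_{i<n}E\eta_i^{\gamma_i}\ \text{ on }U_n .
\]
Given $\tilde v_n$, put $\tilde w_n(z)=\mathbf W(z,\tilde v_n(z)-\tilde v_0(z))$. By \eqref{eqmatch}, its coordinates match those of $w$ on $U_n$. On the axis it takes values in $X$ and satisfies
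\begin{equation}\label{eqwn}
|\tilde w_n-w|\le E\eta_n+\eta_* .
\end{equation}
Let $n<n_*$, and put $\eta=2E\eta_n$ and $\kappa=\eta^{1/2}$. Lemma \ref{lemquadratic} bounds the linear expressions in Lemma \ref{lemlinear} by $O(\eta^2)\le\kappa\eta$. So the coordinates of $\tilde w_n$ satisfy the hypotheses of Lemma \ref{lemlinear} for each $v_l$. We obtain $\tilde v_{n+1}$ on $U(\alpha_{n+1},\beta_n)$, bounded by $r^N$, with
\[
|\tilde v_{n+1}-v|\le r^N\bigl((2E\eta_n)^{3/2}+e^{-r^2}\bigr)\le\eta_n^{5/4}
\]
on the axis. Here we used $r^N\le E$ and $e^{-r}\le\eta_n\le E^{-N_1}$. The difference $\tilde v_{n+1}-\tilde v_n$ is bounded by $2r^N$ on this lens and by $2\eta_n$ on its axis. By \eqref{eqthree} it is at most $E\eta_n^{\gamma_n}$ on $U_{n+1}$. This completes the induction.

The coordinate of $\tilde w_{n_*}$ corresponding to $g$ lies in $\cB$. By \eqref{eqwn} it is within $2E\eta_*\le e^{-cs'/2}$ of $g$ on the axis. Thus $Q(s')$ holds.
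\end{proof}

\begin{proof}[Proof of Proposition \ref{propkey}]
Put $s_0=\log r$. By Lemma \ref{lemreal}(1), a finite $g\in K$ differs on $[-\rho,\rho]$ by $O(r^{-\eps n})$ from its Taylor polynomial of any standard degree $n$, and this polynomial lies in $\cB$. So $P(s_0)$ holds.

By (S4), the infinite numbers among the $\bigl|\log|g(0)|\bigr|$, for $g\in K\setminus\{0\}$, lie in finitely many archimedean classes. Let $s_1\ll\dots\ll s_n$ represent those classes that lie strictly between the classes of $\log r$ and $r$, and put $s_{n+1}=r$. Proposition \ref{propgap} gives $P(s_i)\Rightarrow Q(s_{i+1})$ for $0\le i\le n$. Proposition \ref{proplevel} gives $Q(s_i)\Rightarrow P(s_i)$ for $1\le i\le n$. Hence $Q(r)$ holds.

In particular, for a standard $c>0$, the function $\bar f$ is within $e^{-cr}$ on $[-c\rho,c\rho]$ of a function that is holomorphic and bounded by $r^{O(1)}$ on $|z|\le c\rho$. On $|z|\le c\rho/3$, the latter is within $e^{-r}$ of its Taylor polynomial of degree $r$.
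\end{proof}

\section{Proofs of the main theorems}\label{secmain}

\subsection{Proof of the first main result}

\begin{proof}[Proof of Theorem \ref{thminterior}]
We may assume that $\eps<1$. It suffices to find a family of singular sets $\Sigma_t$ and a constant $A\ge2$ such that, for all $t$, $x_0$ and $r$,
\begin{equation}\label{eqclaim}
f_t\text{ is }(A,r)\text{-approximable on }|x-x_0|\le\dist(x_0,\Sigma_t)\,r^{-\eps}/A .
\end{equation}
Indeed, \eqref{eqinterior} then follows by rescaling the interval of length $\dist(x,\Sigma_t)$ centred at $x$ to $(0,1)$ and applying Lemma \ref{lemapprox}.

Suppose that there is no such pair $(\Sigma,A)$. For each pair, consider the following condition on $(t,x_0,\delta,r)$:
\begin{quote}
$0<A\delta\le\dist(x_0,\Sigma_t)$, and $f_t$ is not $(A,r)$-approximable on the segment $|x-x_0|\le\delta r^{-\eps}/A$.
\end{quote}
It can be satisfied, because \eqref{eqclaim} fails for $(\Sigma,A^2)$. It becomes stronger as $\Sigma$ and $A$ grow. By saturation, one nonstandard tuple $(t,x_0,\delta,r)$ satisfies all these conditions. Then $r$ is infinite, since $|f_t|\le1$. Moreover,
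\begin{equation}\label{eqfar}
|\sigma(t)-x_0|\gg\delta\quad\text{for every definable function }\sigma .
\end{equation}
Proposition \ref{propkey} gives a contradiction once we find a $\delta'\in[\delta,2\delta]$ for which \eqref{eqgeneric} holds.

Let $\sigma(t,\cdot)$ be a definable function. We claim that the set of $\delta'\in[\delta,2\delta]$ with $|\sigma(t,\delta')-x_0|\le4\delta$ has measure $o(\delta)$. Otherwise, by o-minimality and the mean value theorem, it contains a point near which $\sigma(t,\cdot)$ is $C^1$ with derivative less than some standard $N$ in absolute value. Take the largest open interval in $(0,\infty)$ around this point on which the latter holds. Its left endpoint, and the limit of $\sigma(t,\cdot)$ there, are values of definable functions of $t$. That limit is within $(2N+4)\delta$ of $x_0$, contrary to \eqref{eqfar}. This proves the claim.

So finitely many of these sets never cover $[\delta,2\delta]$. By saturation, some $\delta'$ avoids all of them.
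\end{proof}

\subsection{Proof of the second main result}
From now on all objects are standard. Definability refers to an o-minimal expansion $\cS$ of $\Rexp$ with interior estimates. The constants $A_i$ are independent of $t$, of $r$ and of the points considered.

We begin with the device of choosing a curve along which a derivative is almost maximal, as in \cite{Gro,PW}.

\begin{lemma}\label{lemcurve}
Let $S_t\subseteq[-1,1]^N$ be a definable family of $C^1$ manifolds. There are a family of singular sets $\Sigma_t$ and a definable family of maps $\Gamma_t:(0,1)\to[-1,1]^N$, of class $C^1$ outside $\Sigma_t$ and with first coordinate $x$, such that the following holds. If $p\in S_t$ has first coordinate $x\in(0,1)\setminus\Sigma_t$, then $T_pS_t$ contains a vector with first coordinate $1$ and norm at most $2|\Gamma_t'(x)|$.
\end{lemma}

\begin{proof}
Let $\lambda(p)\in[1,\infty]$ be the least norm of a tangent vector at $p$ with first coordinate $1$. Let $\Lambda_t(x)$ be the supremum of $\lambda$ over the fibre of $S_t$ above $x$. A curve in $S_t$ parametrized by $x$ has speed at least $\lambda$.

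If $\Lambda_t=\infty$ on an interval, definable choice gives a definable family of such curves of unbounded length. This is impossible, since their coordinates are bounded and have boundedly many intervals of monotonicity. So $\Lambda_t$ is infinite at only finitely many points. Where the fibre is nonempty and $\Lambda_t(x)<\infty$, choose $\Gamma_t(x)$ in it with $\lambda\ge\Lambda_t(x)/2$. Elsewhere put $\Gamma_t(x)=(x,0,\dots,0)$.
\end{proof}

The next proposition shows that mildness in some of the variables makes the singular set independent of those variables. It resembles the classical theorems on separate analyticity.

\begin{proposition}\label{propseparate}
Let $F_t:(0,1)\times(0,1)^k\to[-1,1]^n$ be a definable family such that $F_t(x,\cdot)$ is $(A,1,C)$-mild for all $t$ and $x$, where $C>0$. There are a constant $A'$ and a family of singular sets $\Sigma_t$ such that, for all $t$, all $y$, all $x\notin\Sigma_t$ and all $r\ge1$,
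\[
|\partial_x^rF_t(x,y)|\le\left(\frac{A'r^{1+2C}}{\dist(x,\Sigma_t)}\right)^r .
\]
\end{proposition}

\begin{proof}
We may assume that $n=1$. Interior estimates with $\eps=C$ give singular sets $\Sigma_{t,y}$ for the functions $F_t(\cdot,y)$. This settles the case $k=0$, so let $k\ge1$.

The points of $\Sigma_{t,y}$ are the values of finitely many definable functions $\sigma_t(y)$, each of class $C^1$ on a dense open definable set. Apply Lemma \ref{lemcurve} to the manifolds $\{(\sigma_t(y),y)\}$ over these sets, and then interior estimates of order one to the curves $\Gamma_t$. We get a family of singular sets $\Sigma_t$ such that, for almost all $y$,
\begin{equation}\label{eqgradient}
|\nabla\sigma_t(y)|\ge\dist(\sigma_t(y),\Sigma_t)/A_1 .
\end{equation}

Fix $t$, $r$, $y_0$ and $x_0\notin\Sigma_t$, and put $d=\dist(x_0,\Sigma_t)$. By the Remez inequality of Brudnyi and Ganzburg \cite{BG}, there is an $N=N(k)$ such that
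\begin{equation}\label{eqremez}
\sup_Q|p|\le e^{Nr}\sup_Y|p|
\end{equation}
for every polynomial $p$ of degree at most $r$, every cube $Q$, and every measurable $Y\subseteq Q$ of at least half the volume. Put $\eta=e^{-(N+1)r}$. By mildness, there is a cube $Q\subseteq(0,1)^k$ containing $y_0$, of side $\ell=r^{-C}/A_2$, on which every $F_t(x,\cdot)$ is within $\eta$ of a polynomial of degree at most $r$.

Let $0<h\le d/2$. At almost every $y$ with $|\sigma_t(y)-x_0|\le h$, some partial derivative satisfies $|\partial_j\sigma_t(y)|\ge d/(2A_1)$, by \eqref{eqgradient}. The set where both inequalities hold meets each line parallel to the $j$-th axis in boundedly many intervals, each of length at most $4A_1h/d$. By Fubini's theorem, the points $y\in Q$ with $\dist(x_0,\Sigma_{t,y})\le h$ have volume at most $A_3h\ell^{k-1}/d$, with $A_3\ge1$. Take $h=d\ell/(2A_3)$, and let $Y$ be the rest of $Q$.

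By \eqref{eqremez} and duality, there are finitely many $y_i\in Y$ and $\lambda_i\in\R$, with $\sum|\lambda_i|\le2e^{Nr}$, such that $p(y_0)=\sum\lambda_ip(y_i)$ for all $p$ of degree at most $r$. Hence, for every $x$,
\[
\Bigl|F_t(x,y_0)-\sum_i\lambda_iF_t(x,y_i)\Bigr|\le3e^{-r}.
\]
Since $\dist(x_0,\Sigma_{t,y_i})>h$, each $F_t(\cdot,y_i)$ is within $\eta$ of its Taylor polynomial of degree $r$ on $|x-x_0|\le hr^{-C}/A_4$. So $F_t(\cdot,y_0)$ is within $5e^{-r}$ of a polynomial of degree at most $r$ on $|x-x_0|\le dr^{-2C}/A_5$. This is \eqref{eqclaim} with $\eps=2C$, and Lemma \ref{lemapprox} completes the proof as before.
\end{proof}

\begin{proposition}\label{propreparam}
Let $F_t$ be as in Proposition \ref{propseparate}. There are a constant $A'$ and finitely many definable families $\phi_t:(0,1)\to(0,1)$, whose images cover $(0,1)$ for each $t$, such that every map $(x,y)\mapsto F_t(\phi_t(x),y)$ is $(A',1,3C)$-mild.
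\end{proposition}

\begin{proof}
We subdivide $(0,1)$ and substitute in $x$ three times, each time keeping the name $F_t$ for the result. This does not affect mildness in $y$. Subdivision points are covered by constant maps, for which the conclusion is clear. The number of pieces is bounded, and can be made independent of $t$ by repetition.

\emph{Step 1: a Lipschitz bound.} The map $F_t$ is $C^1$ on a dense open definable set $O_t$. Apply Lemma \ref{lemcurve} to its graph over $O_t$. As the first derivatives in $y$ are bounded, we get $|\partial_xF_t|\le A_1|\Gamma_t'(x)|$ on $O_t$, for $x\notin\Sigma_t$. Enlarge $\Sigma_t$ so that the fibres of $O_t$ over all $x\notin\Sigma_t$ are dense. Since $F_t$ is uniformly Lipschitz in $y$, it is then continuous at all points with $x\notin\Sigma_t$.

Subdivide further so that on each interval one coordinate of $\Gamma_t$ has the largest derivative in absolute value. This value is at least $1$. Use that coordinate, affinely rescaled to $(0,1)$, as the new variable. Then $F_t$ is continuous and $\partial_xF_t$ is uniformly bounded on a dense open definable set. So $F_t$ is Lipschitz in $x$, uniformly in $t$ and $y$.

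\emph{Step 2: some finite exponent.} Take $\Sigma_t$ from Proposition \ref{propseparate}, and subdivide at its points and at the midpoints between them. Each interval has an endpoint $a\in\Sigma_t$, and $\dist(x,\Sigma_t)=|x-a|$ on it. If its length is $\ell$, substitute
\[
\phi(x)=a\pm\ell e^{1-1/x},
\]
as in \cite{Pila10,BN,VH}. We claim that $F_t(\phi(\cdot),y)$ is $(A_3,r)$-approximable on every segment $J$ of length at most $r^{-2-2C}/A_3$.

If $J$ meets $(0,1/r]$, then $|\phi-a|\le e^{1-r/2}$ on $J$, and by Step 1 a constant will do. Otherwise let $x_1\ge1/r$ be the midpoint of $J$, and put $d=|\phi(x_1)-a|$. Let $p$ be the Taylor polynomial of degree $r$ of $F_t(\cdot,y)$ at $\phi(x_1)$. It is bounded by $2$ on the complex disc of radius $dr^{-2C}/A_2$ around $\phi(x_1)$, and is within $e^{-r}$ of $F_t(\cdot,y)$ on the real diameter. For $A_3$ large, $\phi$ maps the disc $|z-x_1|\le3r^{-2-2C}/A_3$ into that disc, because $|1/z-1/x_1|\le2r^2|z-x_1|$ there. So on $J$ the function $p\circ\phi$ is within $e^{-r}$ of its own Taylor polynomial of degree $r$. This proves the claim.

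\emph{Step 3: the exponent $3C$.} Apply Proposition \ref{propseparate} again, to the new family, and subdivide in the same way. For some $A_4$, the functions $F_t(\cdot,y)$ are now $(A_4,r)$-approximable on two kinds of segments:
\begin{enumerate}
\item[(a)] those of length at most $r^{-2-2C}/A_4$, by Step 2;
\item[(b)] those within $\dist(x,\Sigma_t)\,r^{-2C}/A_4$ of a point $x$, by Taylor's formula.
\end{enumerate}
Fix an integer $N\ge(2+2C)/C$ and substitute $\phi(x)=a\pm\ell x^N$. Let $J$ be a segment of length $|J|\le r^{-3C}/(2NA_4^2)$, with right endpoint $x_1$. If $x_1\le r^{-C}/A_4$, then $\phi(J)$ is of kind (a). Otherwise $\phi(J)$ lies within
\[
N\frac{|J|}{x_1}\,|\phi(x_1)-a|\le\dist(\phi(x_1),\Sigma_t)\,r^{-2C}/A_4
\]
of $\phi(x_1)$, so it is of kind (b). Composition with $\phi$ multiplies degrees by $N$. Hence $F_t(\phi(\cdot),y)$ is $(NA_4,r)$-approximable on $J$.

By Lemma \ref{lemapprox}(1), the same kind of approximation holds in the directions $y_j$. Lemma \ref{lemapprox}(2) now gives the result.
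\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmild}]
By Theorem \ref{thminterior}, the case $\cS=\Pf$ is included in the general one. Cell decomposition and definable choice give finitely many definable families $F_t:(0,1)^m\to X_t$ whose images cover $X_t$.

We show by induction on $k=0,\dots,m$ that these families can be chosen $(A,1,3^{k-m}C)$-mild in their last $k$ variables, with $A$ independent of $t$ and of the other variables. For $k=0$ there is nothing to prove. To pass from $k$ to $k+1$, apply Proposition \ref{propreparam} with parameters $(t,x_1,\dots,x_{m-k-1})$, with $x=x_{m-k}$, and with $y$ the last $k$ variables. This preserves the union of the images. The case $k=m$ is the theorem.
\end{proof}

\subsection{Remarks about the proofs}

\begin{remark}
Deriving Gevrey bounds from the linearization of an equation at a given solution is familiar from the theorems of Maillet type of Malgrange \cite{Mal} and Sibuya \cite{Sib}. Those concern formal solutions. For actual solutions one must also exclude small, rapidly oscillating terms. This is the role of Lemma \ref{lemsplit}, the only place where the intermediate manifolds $V_i$ are used. Lemma \ref{lemlinear} would be false for an operator such as $c^2D^2+1$ with $c$ very small, because of the solution $\sin(x/c)$.
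\end{remark}

\begin{remark}
A single exponential substitution costs more than one unit in the exponent, both in Step 2 above and in \cite{VH}, where it leads to the condition $C>1$. Step 3 recovers the loss. It is available because the substituted function is still definable, so that interior estimates apply to it again. Thus, even for semialgebraic families, our proof of the range $C>0$ leaves the polynomially bounded setting.
\end{remark}

\begin{remark}
The proof of Theorem \ref{thminterior} is not effective. It gives no bounds in terms of the degrees of Pfaffian equations, so it does not replace the effective results of \cite{BNZ,BCN}. Also, unlike in \cite{VH}, our number of charts may depend on $C$.
\end{remark}

\subsection{A diophantine application}
Write $X(\Q,H)$ for the set of rational points of $X$ whose coordinates have height at most $H$. For power-subanalytic families, the next theorem was proved in \cite{CPW} with an unspecified exponent in place of $\eps$, and in \cite{VH} with the exponent $2mn/(n-m)$.

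\begin{theorem}\label{thmpoints}
Let $\{X_t\mid t\in T\}$ be a family of subsets of $(0,1)^n$ definable in $\Pf$, of dimension at most $m$, where $1\le m<n$. For every $\eps>0$ there is a constant $c$ such that, for all $t\in T$ and $H>e$, the set $X_t(\Q,H)$ lies on at most $c(\log H)^\eps$ algebraic hypersurfaces of degree at most $(\log H)^{m/(n-m)}$.
\end{theorem}

\begin{proof}
We use the determinant method \cite{BP}, as in \cite{Pila10}. We may assume that $H$ is large. Put
\[
d=\lfloor(\log H)^{m/(n-m)}\rfloor,\qquad M=\binom{n+d}{n},\qquad r=\lceil d^{n/m}\rceil .
\]
Then $d\log H=O(r)$, and $M^{1/m}$ is comparable to $r$. Apply Theorem \ref{thmmild} with $C=\eps(n-m)/(mn)$, and fix a large constant $R$. The domain of each chart $f$ is covered by $O_R(r^{Cm})=O_R((\log H)^\eps)$ cubes with the following property. After the cube is rescaled to $(-1,1)^m$, the Taylor polynomial $p$ of $f$ of degree $r$ at $0$ is within $R^{-r}$ of $f$, and is bounded by $2$ on the complex polydisc of radius $R$.

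Let $z_1,\dots,z_M$ be points of one cube with $f(z_j)\in X_t(\Q,H)$, and let
\[
\Delta=\det\bigl(f(z_j)^\nu\bigr)_{|\nu|\le d,\ j\le M}.
\]
If $\Delta\ne0$, then $|\Delta|\ge H^{-ndM}\ge e^{-O(rM)}$.

Each entry equals $p(z_j)^\nu$ up to an error of at most $d2^dR^{-r}$. So $\Delta$ is a signed sum of at most $4^M$ products of a $k\times k$ minor of $(p(z_j)^\nu)$ and the complementary minor of the matrix of errors. If $k\le M/2$, the second factor contributes $R^{-rM/2}$. If $k>M/2$, replace each $z_j$ by $\zeta z_j$ in the first factor. The result is bounded by $k!\,2^{dk}$ for $|\zeta|\le R$. Its order of vanishing at $\zeta=0$ is at least the sum of the degrees of the first $k$ monomials in $m$ variables, hence at least $c_1rM$, for some $c_1=c_1(m,n)\in(0,1/2)$. By the Schwarz lemma we obtain
\[
|\Delta|\le e^{O(rM)}R^{-c_1rM},
\]
where the implied constant does not depend on $R$.

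For $R$ large, all these determinants therefore vanish. The points of $X_t(\Q,H)$ that come from one cube then lie on a single hypersurface of degree at most $d$.
\end{proof}

\end{document}
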